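\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\long\def\symbolfootnote[#1]#2{\begingroup\def\thefootnote{\fnsymbol{footnote}}
\footnote[#1]{#2}\endgroup}

\begin{document}

\title[Hook products and character degrees]{Hook products determine almost all partitions up to conjugation}
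\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We prove that almost every partition of $n$ is determined, up to conjugation, by the product of its hook lengths. Thus the symmetric group $S_n$ has $(\frac12+o(1))p(n)$ distinct irreducible character degrees, and almost every irreducible character of the alternating group $A_n$ is the only one of its degree. The result also holds among the partitions with a fixed $d$-core, and hence within blocks. In the opposite direction, we show that for large $n$ some degree is shared by more than $p(n)^{1/5}$ irreducible characters of $S_n$.
\end{abstract}

\symbolfootnote[0]{2020 Mathematics Subject Classification 20C30, 05A17, 60C05}

\symbolfootnote[0]{Keywords: Hook Lengths, Character Degrees, Random Partitions, Core, Entropy}

In \cite{BGO} C.\ Bessenrodt, J.-B.\ Gramain and J.\,B.\ Olsson split the multiset $\cH(\la)$ of hook lengths of a partition $\la$ into the hook lengths of its $d$-core and the generalized hook lengths of its $d$-quotient. This explained a relative hook formula which G.\ Malle and G.\ Navarro \cite{MaNa} had found in their study of blocks whose characters of height zero all have the same degree. Behind both papers lies a basic question about the hook formula
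$$\chi_\la(1)=\frac{n!}{\prod\cH(\la)}\:.$$
When do two irreducible characters of $S_n$, or of one of its blocks, have the same degree?

A partition $\la$ and its conjugate $\la'$ have the same hook lengths, and there are further coincidences. Herman and Chung \cite{HC} found non-conjugate partitions with equal multisets of hook lengths. Craven \cite{Cr} constructed arbitrarily large families of such partitions. He deduced that the largest multiplicity $m(n)$ of a character degree of $S_n$ tends to infinity, which was the missing case of a conjecture of Moret\'o \cite{Mor}. The lower bound given by his construction is a small power of $n$. These are the closest earlier results known to us. They leave open what happens for a typical partition, and how large $m(n)$ really is.

\smallskip

Our main result (Theorem~\ref{main}) says that for almost all $\la$ the single integer $\prod\cH(\la)$ determines the pair $\{\la,\la'\}$. If $p(n)$ is the number of partitions of $n$, it follows that the number of distinct irreducible character degrees of $S_n$ is
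$$\tfrac12\,p(n)\left(1+O\big((\log n)^{-A}\big)\right)$$
for every fixed $A$, and that almost all irreducible characters of $A_n$ are determined by their degrees (Corollary~\ref{degrees}). In particular almost all partitions are determined up to conjugation by their multisets of hook lengths. We prove the theorem for the partitions with any fixed $d$-core, so that it also applies to blocks and to the generalized hook lengths of \cite{BGO} (Corollary~\ref{blocks} and Remark~\ref{relative}).

The exceptional degrees may nevertheless be repeated very often. We show (Theorem~\ref{mult}) that
$$m(n)>p(n)^{1/5}$$
for all large $n$. Hence $\log m(n)$ has the order of magnitude $\sqrt n$.

\smallskip

Recovering $\la$ from $\cH(\la)$ is a form of the problem of recovering a set from its differences, see \cite{RS}. From the product we learn much less: for each large prime $p$, only the number of hook lengths divisible by $p$. We show that these numbers typically determine the two sparse ends of a $\beta$-set for $\la$. Once the ends are known, the same numbers become linear equations for the dense middle part. There are fewer equations than unknowns, but the unknowns are $0$ or $1$, and an entropy argument turns this to account.

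\smallskip

Section~\ref{beta} collects what we need on $\beta$-sets and primes, and section~\ref{random} sets up the probabilistic model. The ends of a $\beta$-set are treated in section~\ref{ends}. In section~\ref{entropy} we prove the entropy inequality, and in section~\ref{middle} we use it to confine the middle part to a short list. The main theorem and its consequences follow in section~\ref{products}. Section~\ref{large}, which is independent of sections~\ref{ends}--\ref{products}, contains the bound for $m(n)$.

\medskip

\section{On $\beta$-sets and prime hook lengths}\label{beta}

It is convenient to use $\beta$-sets which are infinite to the left, because conjugation then becomes a reflection. The elements of $\Z+\frac12$ are called {\em positions}. A position $x$ is {\em even} or {\em odd} according to the parity of $x-\frac12$.

\begin{definition}
{\rm (1)} A {\rm $\beta$-set} is a set $X$ of positions which contains all sufficiently small positions and no sufficiently large ones. Its elements are {\rm beads} and the other positions are {\rm gaps}. The positive beads and the negative gaps are the {\rm active} positions. We put $s_x=1$ if $x$ is a bead and $t_x=1$ if $x$ is active; otherwise these numbers are $0$.

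\smallskip

{\rm (2)} A {\rm hook} of $X$ is a pair $(a,b)$ of a bead $a$ and a gap $b<a$. Its {\rm length} is $a-b$. We write $\cH(X)$ for the multiset of hook lengths and $N_h(X)$ for the number of hooks whose length is divisible by $h$.
\end{definition}

To a partition $\la$ we attach $X(\la)=\{\la_i-i+\frac12\mid i\ge1\}$. The following facts are standard, see \cite[Section 2.7]{JK}.

\smallskip

$\bullet$ We have $\cH(X(\la))=\cH(\la)$ and $|\la|=\sum_x|x|\,t_x$.

$\bullet$ The sets $X+\tau$, $\tau\in\Z$, and $X^*=\{-x\mid x\notin X\}$ have the same hook lengths as $X$. Moreover $X(\la)^*=X(\la')$.

$\bullet$ Define the {\em charge} of a residue class of positions modulo $d$ as the sum of $\sgn(x)t_x$ over this class. Then $X$ has the form $X(\la)$ with $\la$ of $d$-core $\kappa$ if and only if its $d$ charges are those of $X(\kappa)$.

\begin{example}{\rm
The active positions of $X((5,1))$ are $\frac92,-\frac32$, and those of $X((3,3))$ are $\frac52,\frac32,-\frac12,-\frac32$. The multisets of hook lengths are $\{6,4,3,2,1,1\}$ and $\{4,3,3,2,2,1\}$. They are different, but both have product $144$, so both characters of $S_6$ have degree $5$.}
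\end{example}

Comparing exponents of primes, we get at once:

\begin{lemma}\label{primes}
Suppose that $\prod\cH(X)=\prod\cH(X')$ and that all hook lengths of $X$ and $X'$ are at most $M\ge4$. Then $N_p(X)=N_p(X')$ for all primes $p>\sqrt M$. A prime $p>M/2$ is a hook length of $X$ if and only if it is a hook length of $X'$.
\end{lemma}

\begin{lemma}\label{change}
Let $h\in\N$, and let $X$ and $X'$ agree outside an interval $J\subseteq(-h,h)$ of length less than $h$. Let $s'_x$ refer to $X'$. Then
$$N_h(X')-N_h(X)=\sum_{x\in J}(s'_x-s_x)\sum_{k\ge1}(t_{x-kh}-t_{x+kh}).$$
\end{lemma}

\noindent{\bf Proof.} A hook of length $kh$ has at most one end in $J$. For $x\in J$ we have $x-kh<0<x+kh$, so the number of hooks of length $kh$ with end $x$ is $s_xt_{x-kh}+(1-s_x)t_{x+kh}$. \qed

\medskip

We use two classical results on primes. In both, $B>0$ is arbitrary but fixed.

\smallskip

(P1) The number of primes up to $y$ is ${\rm li}(y)+O(y/\log^By)$.

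\smallskip

(P2) (\cite{La}, see also \cite{Mi}.) For all but $O(y/\log^By)$ even integers $0<h\le y$,
$$\sum_{h<m\le y}\Lambda(m)\Lambda(m-h)=\mathfrak S(h)(y-h)+O(y/\log^By).$$
Here $\Lambda$ is the von Mangoldt function, and the singular series satisfies $\mathfrak S(h)>1.3$ for even $h$.

\section{Random $\beta$-sets}\label{random}

Until the end of section~\ref{products} we fix $d\in\N$, a $d$-core $\kappa$ and a real number $A\ge1$. Implied constants may depend on these. The integer $n\equiv|\kappa|\pmod d$ is assumed to be sufficiently large, and $\cP$ is the set of partitions of $n$ with $d$-core $\kappa$ or $\kappa'$. For $d=1$ this is the set of all partitions of $n$. We put
$$\si=\frac{\sqrt{6n}}{\pi},\qquad L=\log\si,\qquad K=A\log L,\qquad U=K^2.$$
Thus $e^K=L^A$, while $e^U$ exceeds every fixed power of $L$ and is $\si^{o(1)}$. By (P1), every interval of length $\si$ inside $[\si,4\si L]$ contains $(1+o(1))\si/L$ primes.

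Let $\QQ$ be the distribution of $X(\la)$ for $\la$ uniform in $\cP$. As in the conditioning device of Fristedt \cite{Fr}, we compare it with a product measure. Under $\PP$ the $t_x$ are independent, and
$$\PP(t_x=1)=\rho_x=\frac1{1+e^{|x|/\si}}\:.$$
So $\frac12e^{-|x|/\si}\le\rho_x\le e^{-|x|/\si}$. Both measures are invariant under $X\mapsto X^*$. An event is {\em negligible} if its $\PP$-probability is $O(n^{-B})$ for every $B$.

We recall some tail bounds. If independent events have probabilities with sum $\nu$, then at least $k$ of them occur with probability at most $\nu^k/k!$, and fewer than $\nu/2$ occur with probability at most $e^{-\nu/8}$. If a function $f$ of $N$ independent variables changes by at most $c$ when one variable is changed, then by \cite{McD}
\begin{equation}\label{mcd}
{\rm Prob}(|f-\EE f|\ge u)\le2\exp\left(-2u^2/Nc^2\right).
\end{equation}

\begin{definition}
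Let $I$ be the set of positions with $|x|\le2U\si$. The {\rm inner word} of a $\beta$-set is $S=(s_x)_{x\in I}$, and its {\rm outer word} is $\xi=(t_x)_{|x|\ge2\si L/3}$.
\end{definition}

\begin{lemma}\label{transfer}
{\rm (1)} A negligible event has $\QQ$-probability $O(n^{-B})$ for every $B$.

\smallskip

{\rm (2)} The distribution of $(S,\xi)$ under $\QQ$ is within total variation distance $\si^{-1/7}$ of the product of the distribution of $S$ under $\QQ$ and the distribution of $\xi$ under $\PP$.
\end{lemma}

\noindent{\bf Proof.} Both statements pass to averages of measures, so we may treat the cores $\kappa$ and $\kappa'$ separately. We consider $\kappa$.

Let $x_0$ be the first position to the right of $I$. Write each position as $x=x_0+i+dj$ with $0\le i<d$ and $j\in\Z$, and let $v_x\in\Z^d\times\Z$ be the pair consisting of the $i$th unit vector and $j$. The vector $v(X)=\sum_x\sgn(x)t_xv_x$ carries the same information as the $d$ charges together with $\sum|x|t_x$. Hence the $\beta$-sets of the partitions of $n$ with core $\kappa$ form a fibre $\{v=v^0\}$. Each of them has $\PP$-probability $e^{-n/\si}/Z_0$, where $Z_0=\prod_x(1+e^{-|x|/\si})$. So $\QQ$ is $\PP$ conditioned on this fibre.

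We have $n/\si=\pi^2\si/6$, and comparison with an integral gives $\log Z_0=\pi^2\si/6+O(1)$. The size of the fibre is the number of $d$-tuples of partitions of total size $w=(n-|\kappa|)/d$. By \cite[Theorem 6.2]{An} it is asymptotic to a positive constant times $w^{-(d+3)/4}\exp(\pi\sqrt{2dw/3})$. Therefore
\begin{equation}\label{fibre}
\PP(v=v^0)\gg\si^{-(d+3)/2},
\end{equation}
which proves (1).

Let $g$ be the distribution under $\PP$ of the contribution to $v$ of the positions with $2U\si<|x|<2\si L/3$. We show that $g$ varies slowly. Put $N=\lfloor\si\rfloor$ and write $\|\cdot\|$ for the distance to $\Z$. For $|\alpha|,|\beta|\le\frac12$ we claim that
\begin{equation}\label{trig}
\sum_{0\le j<N}\|\alpha+j\beta\|^2\gg N\min(1,\alpha^2+N^2\beta^2).
\end{equation}
Indeed, $h=\lfloor\min(N/2,1/(2|\beta|))\rfloor$ satisfies $\|h\beta\|\gg\min(1,N|\beta|)$. Since $\|h\beta\|\le\|\alpha+j\beta\|+\|\alpha+(j+h)\beta\|$, the sum is $\gg N\min(1,N^2\beta^2)$. Now use $|\alpha|\le\|\alpha+j\beta\|+N|\beta|$.

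For $\rho\le\frac12$ we have $|1-\rho+\rho e^{2\pi i\theta}|\le\exp(-4\rho\|\theta\|^2)$. We apply this to the positions $x_0+i+dj$ with $0\le j<N$, where $\rho_x=\si^{-o(1)}$. By \eqref{trig} the Fourier transform of $g$ on $[-\frac12,\frac12]^{d}\times[-\frac12,\frac12]$ satisfies
$$|\hat g(\alpha,\beta)|\le\exp\left(-\si^{1-o(1)}\min(1,|\alpha|^2+\si^2\beta^2)\right).$$
So Fourier inversion gives, for all $u$ and all $z=(z',z'')\in\Z^d\times\Z$,
\begin{align*}
|g(u-z)-g(u)|&\le2\pi\int|\hat g(\alpha,\beta)|\,(|z'||\alpha|+|z''||\beta|)\,d\alpha\,d\beta\\
&\le\si^{-(d+4)/2+o(1)}\,(|z'|+|z''|/\si).
\end{align*}
If $z=v(\xi)$ is the contribution of the outer word, then $|z'|+|z''|/\si$ has expectation at most $\si^{1/3+o(1)}$ under $\PP$. Now
$$\QQ(S,\xi)=\PP(S)\,\PP(\xi)\,g(v^0-v(S)-v(\xi))\,/\,\PP(v=v^0).$$
By \eqref{fibre}, deleting the term $v(\xi)$ changes this function by at most $\si^{-1/6+o(1)}$ in the $\ell^1$-norm. The new function has the form $f(S)\PP(\xi)$. Summing over $\xi$ shows that $f$ is equally close to the distribution of $S$ under $\QQ$, and (2) follows. \qed

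\section{Long hooks and the ends of a $\beta$-set}\label{ends}

A random $\beta$-set has its last active positions near $\pm\si L$. We denote by $E=E(X)$ the set of active positions with $|x|\ge\si(L-14K)$. An active position with
$$\si(L-6K)\le|x|\le\si(L-6K)+\si$$
is called a {\em probe}. For an integer $y$ and a position $x$ we define
$$\Theta_X(y,x)=\sum_{\substack{y<a<y+\si\\ x-a\text{ prime}}}(s_a-s_{a+2})\,N_{x-a}(X).$$

\begin{definition}\label{regular}
A $\beta$-set is {\rm regular} if the following conditions hold both for it and for its image under $X\mapsto X^*$.
\begin{enumerate}
\item[\rm(R1)] No active position has $|x|>\si(L+K)$, and $|E|\le e^{15K}$.
\item[\rm(R2)] If $\sum_{x\in E}c_xx=0$ with $c_x\in\Z$ and $\sum|c_x|\le8$, then all $c_x$ are $0$.
\item[\rm(R3)] For each position $0<x\le2\si L$ there are at least $L^3$ negative probes $b$ such that $x-b$ is prime.
\item[\rm(R4)] For any two distinct positive probes $a,a'$ of equal parity there are at least two negative probes $b$ such that $a-b$ and $a'-b$ are prime.
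\item[\rm(R5)] For each gap $x\ge U\si/2$ there are fewer than $L^3$ negative $b\in E$ such that $x-b\in\cH(X)$.
\item[\rm(R6)] Let $U\si\le y\le3U\si$ and $|x-\si L|\le20K\si$. Then $s_{x+2}-s_x$ equals $1$ if $\Theta_X(y,x)>\si^{3/4}$, equals $-1$ if $\Theta_X(y,x)<-\si^{3/4}$, and equals $0$ otherwise.
\end{enumerate}
\end{definition}

Note that by (R1) all hook lengths are at most $2\si(L+K)$.

\begin{prop}\label{mostregular}
The $\QQ$-probability that $X$ is not regular is $O(L^{-A})$.
\end{prop}

\noindent{\bf Proof.} By symmetry we may disregard $X^*$. The conditions (R1)--(R4) involve only the outer word, so by Lemma~\ref{transfer}(2) we may examine them under $\PP$. For (R5) and (R6) we show that it is a negligible event that they fail while (R1) and (R2) hold.

\smallskip

(R1) The expected number of active positions with $|x|>\si(L+K)$ is $O(e^{-K})$, and the expectation of $|E|$ is $O(e^{14K})$. Apply Markov's inequality.

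\smallskip

(R2) In a non-trivial relation one position is determined by the others and the coefficients. As $\rho_x\le e^{14K}/\si$ in the range of $E$, the expected number of relations is $O(e^{8\cdot14K}/\si)$.

\smallskip

(R3) In the range of the probes we have $e^{6K}/(6\si)\le\rho_b\le e^{6K}/\si$. For given $x$ the expected number of suitable probes is therefore at least $L^5/12$, and failure is negligible.

\smallskip

(R4) Fix a position $a$ in the range of the positive probes. When $b$ runs through the range of the negative probes, $a-b$ runs through the integers of an interval $(y_1,y_2]$ of length $\si+O(1)$, where $y_1\sim2\si L$. Apply (P2) to $y_1$ and $y_2$ with a large $B$, and discard the proper prime powers. We find that for all but at most $\si e^{-13K}$ even $0<h\le\si$ there are at least $\si/L^2$ positions $b$ in this range with $a-b$ and $a-h-b$ prime. The expected number of pairs of probes $a,a-h$ with exceptional $h$ is $O(\si^2e^{-13K}(e^{6K}/\si)^2)=O(e^{-K})$. For any other pair the expected number of suitable negative probes is at least $L^4/6$, and failure is negligible.

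\smallskip

(R5) We condition on a set $E$ satisfying (R1) and (R2). Fix a position $x$ with $U\si/2\le x\le3\si L$; for larger $x$ there is nothing to prove. Call a hook $(a,c)$ {\em false} if $a\ne x$ and $a-c=x-b$ for some negative $b\in E$. If $x$ is a gap, then each $b$ counted in (R5) gives a false hook, so it suffices to count these. A false hook has length at least $\si(L-14K+U/2)$, and so (R1) forces $a\ge U\si/3$ and $c\le-U\si/3$. Thus both ends are active, and they lie at positions $z$ with $\rho_z\le e^{-U/3}$.

There is at most one false hook with both ends in $E$. Indeed, by (R2) an equation $a-c+b=a'-c'+b'$ gives $a=a'$ and either $(b,c)=(b',c')$ or $b=c$. The last case would mean $a=x$.

If exactly one end is in $E$, then the other end is $a=x+c-b$ with $b\neq c$ in $E$, or it is $c=a+b-x$ with $a,b\in E$. By (R2) this other end determines the hook. It lies in a fixed set of at most $|E|^2$ positions, and $|E|^2e^{-U/3}\le e^{-U/4}$. So the probability of at least $L$ such hooks is at most $e^{-UL/4}$.

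The expected number of false hooks with no end in $E$ is at most
$$\sum_{b\in E,\ b<0}(x-b)\,e^{-(x-b)/\si}\le|E|\cdot5L\,e^{14K-U/2}\le e^{-U/4}.$$
Pairs without common ends are hooks independently of each other. Hence the probability of at least $L$ pairwise disjoint ones is at most $e^{-UL/4}$. The same bound holds for the probability that a given position is an end of at least $L$ of them, as there are at most $|E|$ candidates for the other end. If none of these events occurs, a maximal disjoint family shows that there are at most $2L^2$ such hooks.

Outside a negligible event there are thus, for every $x$, at most $1+L+2L^2<L^3$ false hooks.

\smallskip

(R6) Put $\gamma=\si^{1/100}$. The expected number of active positions with $|z|\ge\si(L-8U)$ is $\si^{o(1)}$. Let $\si(L-4U)\le h\le3\si L$. The number of hooks of length $h$ whose ends have opposite signs is a sum of independent indicators, with mean at most $he^{-h/\si}=\si^{o(1)}$. Every other hook of length $h$ has an active end $z$ with $|z|\ge h$. Hence, outside a negligible event, (R1) implies:

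\smallskip

$(*)$ At most $\gamma$ active positions have $|z|\ge\si(L-8U)$, and $N_h(X)\le4\gamma$ for all $h\ge\si(L-4U)$.

\smallskip

Fix $x,y$ as in (R6) and let $J=(y,y+\si+2)$. We condition on $X$ outside $J$, assuming that some completion satisfies (R1) and $(*)$. The numbers $h=x-a$ occurring in $\Theta=\Theta_X(y,x)$ are at least $\si(L-4U)$. By Lemma~\ref{change} and (R1),
$$N_h(X)={\rm const}+\sum_{z\in J}s_z\,k_h(z),\qquad k_h(z)=t_{z-h}-t_{z+h}.$$
As $|z\pm h|\ge\si(L-8U)$, both $\sum_z|k_h(z)|$ and $\sum_h|k_h(z)|$ are at most $\gamma$. Thus $N_h(X)\le5\gamma$ for every completion, and changing one $s_z$ changes $\Theta$ by $O(\gamma)$. By \eqref{mcd}, the event $|\Theta-\EE\Theta|\ge\si^{2/3}$ is negligible.

Put $\theta_a=\rho_a(1-\rho_a)$. The term of $\Theta$ with index $a$ has expectation
$$(\rho_a-\rho_{a+2})\,\EE N_{x-a}+\theta_a(t_{2a-x}-s_x)-\theta_{a+2}(t_{2a+2-x}-s_{x+2}).$$
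Since $\rho_a-\rho_{a+2}=O(1/\si)$, we get from $(*)$ that
$$\EE\Theta=(s_{x+2}-s_x)\sum_a\theta_a+O(\gamma).$$
The sum has $(1+o(1))\si/L$ terms, each at least $e^{-4U}$. It is therefore $\si^{1-o(1)}$, and (R6) follows. \qed

\medskip

The next statement involves no probability.

\begin{prop}\label{align}
Let $X$ and $Y$ be regular $\beta$-sets with $\prod\cH(X)=\prod\cH(Y)$. After replacing $Y$ by $Y^*$ if necessary, there is an integer $\tau$ with $|\tau|\le8K\si$ such that $X$ and $Y+\tau$ agree at all positions with $|x|\ge U\si$.
\end{prop}

\noindent{\bf Proof.} Let $G(X)$ be the graph whose edges are the hooks of $X$ of prime length at least $2\si(L-6K)$. By (R1) each edge joins a positive and a negative element of $E$, both of absolute value between $\si(L-13K)$ and $\si(L+K)$. By (R2) different edges have different lengths. So Lemma~\ref{primes} gives a length preserving bijection between the edges of $G(X)$ and those of $G(Y)$.

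Again by (R2), four edges with lengths $p_1,p_2,p_3,p_4$ form a $4$-cycle, in this cyclic order, if and only if $p_1+p_3=p_2+p_4$ and $p_1\notin\{p_2,p_4\}$. Hence the bijection preserves $4$-cycles with their cyclic order.

Let $G_0$ be the subgraph of $G(X)$ on the even positive probes and the odd negative probes. By (R3) each side has at least two vertices, and by (R4) any two vertices on one side have at least two common neighbours in $G_0$. Thus $G_0$ is connected, all degrees are at least $2$, and any two edges with a common vertex lie on a $4$-cycle. It follows that the edges of $G_0$ at a vertex $z$ are mapped to pairwise intersecting edges. As $G(Y)$ is bipartite, these have a unique common vertex $\varphi(z)$.

Let $ab$ be an edge of $G_0$, and let $a,b,a',b'$ be a $4$-cycle through it. The images of $ab'$ and $a'b$ are disjoint, so $\varphi(a)\ne\varphi(b)$. Hence the image of $ab$ joins $\varphi(a)$ and $\varphi(b)$. Since $G_0$ is connected, $\varphi$ preserves all signs or reverses all signs. Replacing $Y$ by $Y^*$ if necessary, we may assume the former. Then $a-b=\varphi(a)-\varphi(b)$ on every edge, and so $\varphi(z)=z-\tau$ for an integer $\tau$. The ranges of $z$ and $\varphi(z)$ give $|\tau|\le8K\si$.

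Put $X'=Y+\tau$. It agrees with $X$ at the vertices of $G_0$ and, by (R1), at all positions with $|x|>\si(L+9K)$. We claim:

\smallskip

$(**)$ If all negative probes of $X$ of one parity are gaps of $X'$, then $X$ and $X'$ agree at all positions $x\ge U\si$ of the other parity.

\smallskip

Suppose that they differ at such an $x$. By (R3) there are at least $L^3$ negative probes $b$ of $X$ with $x-b$ prime. These $b$ have the given parity, so they are gaps of both sets. The primes $x-b$ are thus hook lengths of the set which contains $x$. They exceed $\si(L+K)$, so by Lemma~\ref{primes} they are hook lengths of both sets. If $x\notin X$, this contradicts (R5) for $X$. If $x\notin X'$, it contradicts (R5) for $Y$, because $x-\tau\ge U\si/2$ and $b-\tau\in E(Y)$. This proves $(**)$. Applying $X\mapsto X^*$, we obtain its mirror image as well.

By $(**)$, the sets $X$ and $X'$ agree at all even positions $x\ge U\si$. Let $y=\lceil2U\si\rceil$, and let $x$ be odd with $\si(L-6K)\le x\le\si(L+9K)$. All indices $a$ in the sum $\Theta_X(y,x)$ are even, so with Lemma~\ref{primes} we get
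$$\Theta_X(y,x)=\Theta_{X'}(y,x)=\Theta_Y(y-\tau,x-\tau).$$
Then (R6) for $X$ and $Y$ gives $s_{x+2}-s_x=s'_{x+2}-s'_x$. By downward induction $X$ and $X'$ agree at all odd $x\ge\si(L-6K)$.

Now all positive probes of $X$ are beads of $X'$. By the mirror image of $(**)$ the two sets agree at all $x\le-U\si$. In particular all negative probes of $X$ are gaps of $X'$, and a last application of $(**)$ completes the proof. \qed

\section{An entropy inequality}\label{entropy}

In this section all random variables take finitely many values, and $\Ent$ denotes Shannon entropy with natural logarithms.

Let $I$ be any finite set and let $S$ be a random element of $\{0,1\}^I$, with arbitrary distribution. For each $b$ in a finite probability space let $D_b\in\{0,1\}^r$ be a function of $S$, and let $\Gamma_b\subseteq I$ be a set such that every $S_x$, $x\in\Gamma_b$, is one of the coordinate functions of $D_b$. We assume that each $x\in I$ lies in $\Gamma_b$ with probability at least $\eta>0$. Then for every random variable $Z$ we have Shearer's inequality \cite{CGFS}
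\begin{equation}\label{shearer}
\EE_b\Ent(D_b\mid Z)\ge\eta\Ent(S\mid Z).
\end{equation}
To see this, order $I$ and note that $\Ent(D_b\mid Z)\ge\sum_{x\in\Gamma_b}\Ent(S_x\mid S_{<x},Z)$.

A {\em query of size $k$} consists of $k$ random indices $b_1,\ldots,b_k$ and $k$ uniform signs $\varepsilon_1,\ldots,\varepsilon_k$, independent of each other and of everything else. Its {\em answer} is $\sum_j\varepsilon_jD_{b_j}\in\Z^r$. We write $F(k\mid Z)$ for the entropy of the answer, given $Z$ and the query.

We show that a large query reveals much more than \eqref{shearer} suggests. The parity trick in the proof is the one behind the coin weighing schemes of Cantor and Mills \cite{CM} and Lindstr\"om \cite{Li}; for a related use with entropy see \cite{GMT}. Making variables nearly independent by conditioning on further samples is an idea from \cite{Mon} and \cite{RT}.

\begin{prop}\label{growth}
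Let $m\in\N$ satisfy $m^4\eta\le\frac12$. For every $Z$ there is a $k<2^m$ such that
$$F(k\mid Z)\ge\tfrac18\,m\,\eta\,\Ent(S\mid Z).$$
\end{prop}

\noindent{\bf Proof.} Put $H=\Ent(S\mid Z)$ and $B=m\eta H/8$. Assume that $F(2^j-1\mid Z)<B$ for $1\le j\le m$. In particular $H>0$.

A {\em round} consists of independent queries of the sizes $2^j-1$, $1\le j\le m$, together with their answers. Let $W_1,W_2,\ldots$ be rounds with independent queries, all about the same $S$, and put $Z_i=(Z,W_1,\ldots,W_i)$. The number
$$u_i=\Ent(S\mid Z_i)-\Ent(S\mid Z_{i+1})$$
is the entropy of the answers of a new round, given its queries and $Z_i$. Hence $mB\ge u_0\ge u_1\ge\cdots\ge0$. Among the $2m^2$ multiples of $3$ in $[0,6m^2)$ we can therefore find an $i$ with
$$u_i-u_{i+3}\le\epsilon:=\frac{mB}{2m^2}=\frac{\eta H}{16}\:.$$
We fix this $i$ and put $f_j=F(2^j-1\mid Z_i)$. Since $\Ent(S\mid Z_i)\ge H-6m^3B\ge H/2$, inequality \eqref{shearer} gives $f_1\ge\eta H/2$.

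Consider the four rounds $W_{i+1},\ldots,W_{i+4}$. Given $Z_i$, the mutual information between any one of them and the other three is $u_i-u_{i+3}\le\epsilon$. So the answer of size $2^j-1$ in one round has entropy at least $f_j-\epsilon$, even when $Z_i$, all queries and the other three rounds are given.

Let $j<m$. Let $C$ and $C'$ be the answers of size $1$ in the first two of these rounds, and let $V$ and $V'$ be the answers of size $2^j-1$ in the last two. As the signs are uniform, each of
$$T=C+V+V',\qquad T'=C'+V-V'$$
is the answer to a query of size $2^{j+1}-1$.

Suppose that the queries and $C'$ are known. Then $T$ and $T'$ determine $C+2V$, and so $C$ modulo $2$. But $C$ is a known sign times a vector of zeros and ones. Thus they determine $C$, and then also $V$ and $V'$. With all entropies conditional on $Z_i$ and the queries, we obtain
$$2f_{j+1}\ge\Ent(T,T'\mid C')=\Ent(C,V,V'\mid C')\ge f_1+2f_j-3\epsilon.$$
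Hence $f_{j+1}\ge f_j+\frac5{32}\eta H$, and $f_m\ge\frac5{32}m\eta H>B$. On the other hand $f_m\le F(2^m-1\mid Z)<B$, a contradiction. \qed

\section{The middle of a $\beta$-set}\label{middle}

We return to the notation of section~\ref{random}. For a prime $p$ with $0.7\,\si L\le p\le0.8\,\si L$ we put
$$R_p=\sum_{x\in I}s_x\,(t_{x-p}-t_{x+p}),$$
and we let $R$ be the vector of all these $R_p$. It is a bilinear function of the inner word $S$ and the outer word $\xi$. For a regular $\beta$-set, Lemma~\ref{change} shows that $R_p$ is the part of $N_p$ which depends on $S$.

\begin{prop}\label{list}
One can attach to each pair $(\xi,R)$ a set $\cL(\xi,R)\subseteq\{0,1\}^I$ with at most $\exp(\si e^{-L^{1/6}})$ elements, in such a way that
$$\QQ\big(S\notin\cL(\xi,R)\big)=O(L^{-A}).$$
\end{prop}

\noindent{\bf Proof.} By Lemma~\ref{transfer}(2) we may assume that $S$ and $\xi$ are independent and that $\xi$ is distributed as under $\PP$. We show that then
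\begin{equation}\label{small}
\Ent(S\mid\xi,R)\le\si e^{-L^{1/5}}.
\end{equation}
This suffices. Indeed, let $\cL(\xi,R)$ consist of the words whose conditional probability, given $\xi$ and $R$, is at least $\exp(-\si e^{-L^{1/6}})$, and let it be empty if $(\xi,R)$ has probability $0$. By \eqref{small} and Markov's inequality, $S$ lies outside this list with probability at most $\exp(L^{1/6}-L^{1/5})$.

Let $M=\lfloor L/(200U)\rfloor$ and $y_i=0.7\,\si L+12iU\si$ for $1\le i\le M$. Let $R^i$ be the vector of the $R_p$ with $|p-y_i|\le3U\si$. Apart from $S$ it involves only the part $\xi^i$ of $\xi$ at the positions with $\big||z|-y_i\big|\le5U\si$. These parts are independent. Put $Z_i=(\xi^1,R^1,\ldots,\xi^i,R^i)$.

Fix $i$ and put $H=\Ent(S\mid Z_{i-1})$. For any integer valued function $f$ on the positions of $\xi^i$, let $R^i(f)$ be obtained from $R^i$ by substituting $f$ for $\xi^i$, and let
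$$\phi(f)=\Ent(R^i(f)\mid Z_{i-1}).$$
Then $0\le\phi(f)\le H$, and by linearity $\phi(f-f')\le\phi(f)+\phi(f')$. Since $\xi^i$ is independent of $(S,Z_{i-1})$, we have
\begin{equation}\label{step}
\Ent(S\mid Z_i)=H-\EE\phi(\xi^i).
\end{equation}

Choose a position $b$ in $J=[y_i,y_i+\si]$ with probability $e^{-b/\si}/\nu$, where $\nu=\sum_{z\in J}e^{-z/\si}\ge\frac12\si^{1/5}$. Let $1_b$ be its indicator function and put $D_b=-R^i(1_b)$. The coordinate of $D_b$ at $p$ is $s_{b-p}$ if $b-p\in I$, and $0$ otherwise. For $x\in I$ we always have $|b-x-y_i|\le3U\si$, and $b-x$ is prime with probability at least $\eta=1/(3L)$. So Proposition~\ref{growth} applies with $m=\lfloor L^{1/4}\rfloor$. It gives a $k<2^m$ with
$$\EE\phi(f^+-f^-)\ge\frac{mH}{24L}\:,$$
where $f^+$ and $f^-$ are the sums of the $1_{b_j}$ with positive and with negative sign in a query of size $k$.

Next we show that adding these few points hardly changes the distribution of $\xi^i$. If $f$ is a function with values $0$ and $1$ which has $c(f)$ ones in $J$, then
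$${\rm Prob}(\xi^i+1_b=f)=\sum_{z\in J,\ f(z)=1}\frac{e^{-z/\si}}{\nu}\,\PP(\xi^i=f-1_z)=\frac{c(f)}{\nu}\,\PP(\xi^i=f).$$
The variable $c(\xi^i)$ has mean $\nu(1+O(\si^{-0.7}))$ and variance at most $\nu$. So the total variation distance between $\xi^i+1_b$ and $\xi^i$ is at most $\EE|1-c(\xi^i)/\nu|\le2\si^{-1/10}$. Conditioning on the signs and adding one point at a time, we get
$$\EE\phi(f^+-f^-)\le\EE\phi(\xi^i+f^+)+\EE\phi(\xi^i+f^-)\le2\,\EE\phi(\xi^i)+2k\si^{-1/10}H.$$
As $k=\si^{o(1)}$, it follows that $\EE\phi(\xi^i)\ge mH/(50L)$.

By \eqref{step}, each of the $M$ steps multiplies the conditional entropy of $S$ by at most $1-m/(50L)$. Hence
$$\Ent(S\mid\xi,R)\le|I|\exp\left(-\frac{Mm}{50L}\right)\le5U\si\exp\left(-\frac{L^{1/4}}{20000\,U}\right),$$
which implies \eqref{small}. \qed

\section{Hook products and character degrees}\label{products}

It remains to exclude the wrong members of the list. For this we use the positions in
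$$J_0=[5U\si,6U\si].$$
They belong to the ends determined in Proposition~\ref{align}, but they play no part in forming the list.

\begin{lemma}\label{test}
Fix two different patterns of beads and gaps outside $J_0$ which agree outside $[-U\si,U\si]$ and have finitely many active positions. Complete them to $\beta$-sets $X$ and $X'$ by the same pattern on $J_0$, chosen according to $\PP$. Then the probability that $N_p(X)=N_p(X')$ for all primes $4U\si\le p\le7U\si$ is at most $\exp(-\si e^{-7U})$.
\end{lemma}

\noindent{\bf Proof.} Put $\delta_x=s'_x-s_x$, and let $x_1$ be the largest position with $\delta_{x_1}\ne0$. For $|x|\le U\si$ and $p$ as in the statement, the only one of the positions $x\pm kp$ which can lie in $J_0$ is $x+p$. So Lemma~\ref{change} gives
$$N_p(X')-N_p(X)={\rm const}-\sum_{a\in J_0}\delta_{a-p}\,t_a.$$
If $a\in J_0$ and $p=a-x_1$ is prime, then the equation $N_p(X)=N_p(X')$ determines $t_a$ from the $t_{a'}$ with $a'<a$. Given these, it holds with probability at most $1-\rho_a$. There are at least $\si/L$ such $a$, and each has $\rho_a\ge\frac12e^{-6U}$. \qed

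\medskip

We can now prove our main result.

\begin{theorem}\label{main}
Fix $d\in\N$, a $d$-core $\kappa$ and $A\ge1$. For $n\equiv|\kappa|\pmod d$ let $\cP$ be the set of partitions of $n$ with $d$-core $\kappa$ or $\kappa'$. Then all but $O(|\cP|/(\log n)^A)$ partitions $\la\in\cP$ have the following property:
$$\mu\in\cP\ \text{ and }\ \prod\cH(\mu)=\prod\cH(\la)\quad\Longrightarrow\quad\mu\in\{\la,\la'\}.$$
In particular this holds for the set of all partitions of $n$.
\end{theorem}

\noindent{\bf Proof.} For a $\beta$-set $X$ and an integer $\tau$ with $|\tau|\le8K\si$, let $\xi^\tau$ and $R^\tau$ be the outer word and the vector $R$ of $X-\tau$. Thus
$$R^\tau_p=\sum_{x\in I+\tau}s_x\,(t_{x-p}-t_{x+p}).$$
We say that $X'$ is a {\em rival} of $X$ if $X'\ne X$, the two sets agree outside $[-U\si,U\si]$, and for some such $\tau$ the inner word of $X'-\tau$ lies in $\cL(\xi^\tau,R^\tau)$.

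The set $I+\tau$ contains all positions in $[-U\si,U\si]$, so $X$ has at most $(16K\si+1)\exp(\si e^{-L^{1/6}})$ rivals. Neither $I+\tau$ nor the positions entering $\xi^\tau$ meet $J_0$. Hence the patterns of the rivals outside $J_0$ depend only on $X$ outside $J_0$. We condition on the latter and apply Lemma~\ref{test} to each rival. Since $U=o(L^{1/6})$, the following event $\mathcal B$ is negligible: there is a rival $X'$ with $N_p(X')=N_p(X)$ for all primes $4U\si\le p\le7U\si$.

Call $\la\in\cP$ {\em good} if both $X(\la)$ and $X(\la')$ are regular, satisfy $S\in\cL(\xi,R)$, and lie outside $\mathcal B$. By Propositions~\ref{mostregular} and~\ref{list} and Lemma~\ref{transfer}(1), all but $O(|\cP|L^{-A})$ elements of $\cP$ are good.

Let $\la$ and $\mu$ be good with $\prod\cH(\la)=\prod\cH(\mu)$, and assume that $\mu\notin\{\la,\la'\}$. Put $X=X(\la)$. After replacing $\mu$ by $\mu'$ if necessary, Proposition~\ref{align} gives a $\tau$ with $|\tau|\le8K\si$ such that $X'=X(\mu)+\tau$ agrees with $X$ outside $[-U\si,U\si]$. We have $X'\ne X$ because $\mu\ne\la$. The outer word of $X(\mu)$ is $\xi^\tau$. By Lemma~\ref{primes} we have $N_p(X')=N_p(X)$ for all primes $p\ge\si$. For $0.7\,\si L\le p\le0.8\,\si L$ the terms with $k\ge2$ in Lemma~\ref{change} vanish by (R1), so that
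$$\sum_{x\in I+\tau}(s'_x-s_x)(t_{x-p}-t_{x+p})=0.$$
This says that the vector $R$ of $X(\mu)$ is $R^\tau$. As $\mu$ is good, the inner word of $X(\mu)$ lies in $\cL(\xi^\tau,R^\tau)$. So $X'$ is a rival of $X$ and $X\in\mathcal B$, a contradiction.

Thus any hook product is attained by at most two good partitions, and these are conjugate. A good partition can therefore violate the statement only by sharing its product with a partition which is not good. Each of the latter accounts for at most two such violations, and the result follows. \qed

\medskip

The self-conjugate partitions of $n$ correspond to partitions into distinct odd parts, so there are at most $\exp(\pi\sqrt{n/3})$ of them. This is far smaller than the error term in the theorem.

\begin{cor}\label{degrees}
Let $A\ge1$ be fixed.

{\rm (1)} The number of distinct irreducible character degrees of $S_n$ is
$$\tfrac12\,p(n)\left(1+O\big((\log n)^{-A}\big)\right).$$

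{\rm (2)} The proportion of irreducible characters of $A_n$ which share their degree with another irreducible character of $A_n$ is $O((\log n)^{-A})$.

{\rm (3)} All but $O(p(n)/(\log n)^A)$ partitions of $n$ are determined up to conjugation by their multiset of hook lengths.
\end{cor}

\noindent{\bf Proof.} We take $d=1$. Then (3) is clear, and (1) follows from the hook formula. The group $A_n$ has one irreducible character of degree $\chi_\la(1)$ for each pair $\la\ne\la'$, and two further irreducible characters for each self-conjugate partition. The characters of the first kind for which $\la$ satisfies Theorem~\ref{main} have degrees which occur only once among those of the first kind. A character of the second kind shares its degree with at most one of them. This gives (2). \qed

\medskip

For a prime $d$, the partitions of $n$ with a given $d$-core label the characters in a $d$-block of $S_n$ \cite[6.1.21]{JK}. Hence we obtain

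\begin{cor}\label{blocks}
Fix a prime $d$ and a $d$-core $\kappa$. Let $B_w$ be the $d$-block of $S_{|\kappa|+dw}$ with core $\kappa$, and let $k(B_w)$ be the number of its irreducible characters. As $w\to\infty$, the number of distinct degrees in $B_w$ is asymptotic to $k(B_w)$ if $\kappa\ne\kappa'$, and to $\frac12k(B_w)$ if $\kappa=\kappa'$.
\end{cor}

\begin{rem}\label{relative}{\rm
For any $d$, the relative hook formula of \cite[Section 4]{BGO} reads
$$\prod\cH(\la)=\prod\cH(\kappa)\cdot\Big|\prod\cH^\delta(Q)\Big|.$$
Here $Q$ is the balanced $d$-symbol of the $d$-quotient of $\la$, and the generalized hook length function given by $\delta$ depends only on the core $\kappa$, provided that $\beta$-sets of cardinality divisible by $d$ are used. So Theorem~\ref{main} says that for almost all balanced $d$-symbols $Q$ of a given large weight, the integer $|\prod\cH^\delta(Q)|$ determines $Q$ among the symbols of that weight. When $\kappa=\kappa'$, this is to be read up to the involution induced by conjugation. For the relation of such products to Schur elements of Ariki--Koike algebras see \cite{CGJ}.}
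\end{rem}

\section{Degrees of large multiplicity}\label{large}

The proof of Theorem~\ref{main} rests on the long rows and columns of a typical partition. If these are absent, there may be too few primes to tell the partitions apart. Recall that $m(n)$ is the largest number of irreducible characters of $S_n$ which have the same degree.

\begin{theorem}\label{mult}
As $n\to\infty$,
$$\log m(n)\ge\left(\sqrt2\,(2\log2-1)-o(1)\right)\sqrt n.$$
In particular $m(n)>p(n)^{1/5}$ for all sufficiently large $n$.
\end{theorem}

\noindent{\bf Proof.} Put $k=\lfloor\sqrt{2n}\rfloor$, $n_0=\lfloor k^2/2\rfloor$ and $N=2k+1$. Then $0\le n-n_0\le k$. The Gaussian polynomials are symmetric and unimodal \cite[Section 3.5]{An}, so at least $\binom{2k}{k}/(k^2+1)\ge2^N/N^3$ partitions of $n_0$ fit into a $k\times k$ square. Inserting a part $n-n_0$, we get as many partitions of $n$ with at most $k+1$ rows and $k$ columns. Their $\beta$-sets are among the $2^N$ $\beta$-sets whose active positions lie in $[-k-\frac12,k-\frac12]$.

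Choose $X$ uniformly among these $2^N$ sets. All its hook lengths are less than $N$. For a prime $p<N$ let $f_p$ be the exponent of $p$ in $\prod\cH(X)$. Changing $X$ at the $i$th of the $N$ positions changes $f_p$ by at most the exponent of $p$ in $(i-1)!\,(N-i)!$, hence by at most $2N/p$. By \eqref{mcd}, all but a proportion $2N\exp(-2\log^2N)$ of the sets satisfy
$$|f_p-\EE f_p|<\frac{2N^{3/2}\log N}{p}\qquad\text{for all primes }p<N.$$
Therefore at least $2^N/(2N^3)$ partitions of $n$ have their hook product in a set of cardinality at most
$$\prod_{p<N}\frac{5N^{3/2}\log N}{p}=\exp\left(\big(\tfrac32-1+o(1)\big)N\right),$$
where we used the prime number theorem. So some product is attained at least $\exp((\log2-\frac12-o(1))N)$ times. As $N\sim2\sqrt{2n}$, this is the first assertion. The second follows from $\sqrt2(2\log2-1)>0.54$ and $\log p(n)\le\pi\sqrt{2n/3}<2.57\sqrt n$. \qed

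\begin{rem}{\rm
Together with the trivial bound $m(n)\le p(n)$, this determines the order of magnitude of $\log m(n)$. We do not know whether $\log m(n)/\sqrt n$ converges.}
\end{rem}

\begin{thebibliography}{99}

\bibitem{An} G.\,E. Andrews, {\em The Theory of Partitions}, Addison-Wesley, 1976.

\bibitem{BGO} C. Bessenrodt, J.-B. Gramain and J.\,B. Olsson, Generalized hook lengths in symbols and partitions, {\em J. Algebraic Combin.} 36 (2012), 309--332; arXiv:1101.5067.

\bibitem{CM} D.\,G. Cantor and W.\,H. Mills, Determination of a subset from certain combinatorial properties, {\em Canad. J. Math.} 18 (1966), 42--48.

\bibitem{CGJ} M. Chlouveraki, J.-B. Gramain and N. Jacon, Generalised hook lengths and Schur elements for Hecke algebras, arXiv:2406.19313.

\bibitem{CGFS} F.\,R.\,K. Chung, R.\,L. Graham, P. Frankl and J.\,B. Shearer, Some intersection theorems for ordered sets and graphs, {\em J. Combin. Theory Ser. A} 43 (1986), 23--37.

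\bibitem{Cr} D.\,A. Craven, Symmetric group character degrees and hook numbers, {\em Proc. London Math. Soc.} (3) 96 (2008), 26--50.

\bibitem{Fr} B. Fristedt, The structure of random partitions of large integers, {\em Trans. Amer. Math. Soc.} 337 (1993), 703--735.

\bibitem{GMT} B. Green, F. Manners and T. Tao, Sumsets and entropy revisited, {\em Random Structures Algorithms} 66 (2025).

\bibitem{HC} J.\,E. Herman and F.\,R.\,K. Chung, Some results on hook lengths, {\em Discrete Math.} 20 (1977), 33--40.

\bibitem{JK} G. James and A. Kerber, {\em The Representation Theory of the Symmetric Group}, Addison-Wesley, 1981.

\bibitem{La} A.\,F. Lavrik, On the twin prime hypothesis of the theory of primes by the method of I.\,M. Vinogradov, {\em Soviet Math. Dokl.} 1 (1960), 700--702.

\bibitem{Li} B. Lindstr\"om, On a combinatorial problem in number theory, {\em Canad. Math. Bull.} 8 (1965), 477--490.

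\bibitem{MaNa} G. Malle and G. Navarro, Blocks with equal height zero degrees, {\em Trans. Amer. Math. Soc.} 363 (2011), 6647--6669; arXiv:0909.4190.

\bibitem{McD} C. McDiarmid, On the method of bounded differences, in {\em Surveys in Combinatorics, 1989}, Cambridge University Press, 1989, 148--188.

\bibitem{Mi} H. Mikawa, On prime twins, {\em Tsukuba J. Math.} 15 (1991), 19--29.

\bibitem{Mon} A. Montanari, Estimating random variables from random sparse observations, {\em European Trans. Telecommun.} 19 (2008), 385--403.

\bibitem{Mor} A. Moret\'o, Complex group algebras of finite groups: Brauer's Problem 1, {\em Adv. Math.} 208 (2007), 236--248.

\bibitem{RT} P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, in {\em Proc. 23rd ACM-SIAM Symposium on Discrete Algorithms}, 2012, 373--387.

\bibitem{RS} J. Rosenblatt and P.\,D. Seymour, The structure of homometric sets, {\em SIAM J. Algebraic Discrete Methods} 3 (1982), 343--350.

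\end{thebibliography}

\end{document}
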